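\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cl}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{df}{Definition}

\newcommand{\g}{\mathfrak g}
\newcommand{\be}{\mathfrak b}
\newcommand{\n}{\mathfrak n}
\newcommand{\q}{\mathfrak q}
\newcommand{\rr}{\mathfrak r}
\newcommand{\ut}{\mathfrak u}
\newcommand{\BC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\md}{/\!\!/}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\GR}[2]{\mathsf{#1}_{#2}}
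\newcommand{\bb}{\boldsymbol b}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Invariants of ad-nilpotent ideals]{The Grosshans property, rational singularities, and Poisson centre for ad-nilpotent ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex reductive group without simple factors of type $\mathsf E$ or $\mathsf F$, and $H$ any subgroup normalised by a Borel subgroup. For an affine $G$-variety $X$, we prove that {\sf (i)} $\BC[X]^H$ is finitely generated, and {\sf (ii)} $X\md H$ has rational singularities if $X$ has. This settles the Borel-regular case of the Popov--Pommerening conjecture for all classical groups. As an application, the finiteness theorem of Joseph and Panyushev for the Poisson centre of a nilradical is extended to the ad-nilpotent ideals lying between a nilradical and its optimisation, provided that the Levi subalgebra has no factor of type $\mathsf E$. The proof combines a criterion for finite generation, deduced from the minimal model programme, with one explicit vector in the simple module of highest weight $2\rho$.
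\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let $G$ be a connected complex reductive group and $B=TU$ a Borel subgroup. A unipotent subgroup $H\subset G$ is a {\it Grosshans subgroup\/} if $\BC[X]^H$ is finitely generated for every affine $G$-variety $X$. By Nagata's counterexample~\cite{nag}, this is a genuine restriction. The basic positive example is the unipotent radical $N$ of a parabolic subgroup $P=L{\cdot}N$, see~\cite{HM,gr97}. The nilradicals $\n=\operatorname{Lie}N$ also behave well in the coadjoint representation, which does not extend to $G$. Namely, the Poisson centre $\cZ(\n)=\cS(\n)^N$ is finitely generated~\cite{jos77}, and Panyushev has shown that its spectrum has rational singularities~\cite[Theorem\,6.7]{p23}.

These facts have a common explanation. The quotient $U/N$ is a maximal unipotent subgroup of a reductive group $L$ that normalises $N$. Therefore the $N$-invariants are controlled by the $U$-invariants.

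\subsection{}
The nilradicals form a small part of the family of {\it ad-nilpotent ideals}, i.e., $\be$-stable subspaces $\rr\subset\ut$. For $\GR{B}{l}$ or $\GR{C}{l}$, there are $2^l$ nilradicals and $\binom{2l}{l}$ ideals. Other examples are the terms of the lower central series of a nilradical and the abelian ideals of $\be$. Some invariant theory survives for all ideals; for instance, $\cS(\rr)^U$ is a polynomial algebra~\cite[Remark\,6.5]{p23}. But there is no longer a reductive group that allows one to pass from $U$ to $R=\exp(\rr)$.

In the late 1970s, Popov and Pommerening conjectured that every unipotent subgroup normalised by a maximal torus is Grosshans. The groups $R=\exp(\rr)$ constitute the {\it Borel-regular\/} case of that conjecture. Apart from the nilradicals, the following is known about it; we refer to~\cite{ber} for the history.

\begin{itemize}
\item Tan treated $\GR{A}{l}$ with $l\le 4$, $\GR{B}{2}$, and $\GR{G}{2}$.
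\item Grosshans treated the case in which the positive roots outside $\rr$ are linearly independent. This includes $R=(U,U)$, which is studied in detail in~\cite{p10}.
\item For $SL_n$, all Borel-regular subgroups are Grosshans. This is due to A'Campo-Neuen and, in a more general form, to B\'erczi~\cite{ber}.
\item For the orthogonal and symplectic groups, B\'erczi~\cite{ber} treated the {\it fat\/} ideals. These contain the nilradical of the stabiliser of a maximal isotropic subspace.
\end{itemize}

Our main result removes all restrictions on the ideal for the classical groups.

\begin{thm}\label{thm:main}
Suppose that $G$ has no simple factors of type $\mathsf E$ or $\mathsf F$. Let $H\subset G$ be a closed subgroup normalised by a Borel subgroup, and $X$ an affine $G$-variety. Then
\begin{itemize}
\item[\sf (i)] the algebra $\BC[X]^H$ is finitely generated;
\item[\sf (ii)] if $X$ has rational singularities, then so has $X\md H=\Spec\BC[X]^H$.
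\end{itemize}
In particular, $\exp(\rr)$ is a Grosshans subgroup for every ad-nilpotent ideal\/ $\rr$ of a classical Lie algebra.
\end{thm}

\subsection{}
The proofs in~\cite{ber} exhibit an affine embedding of $G/R$ and estimate the dimension of its boundary. We construct neither an embedding nor generators. The role of the missing Levi subgroup is played by a volume form.

Let $S$ be a smooth quasi-affine variety with a nowhere vanishing volume form $\omega$. Suppose that, for some $h\in\BC[S]$, the subset $\{h\ne0\}$ is affine and $\omega/h$ is a product of logarithmic differentials. We observe that $\BC[S]$ is then finitely generated and has rational singularities (Theorem~\ref{thm:crit}). This rests on the theorem of Birkar, Cascini, Hacon and McKernan~\cite{BCHM}. The idea of applying that theorem to a perturbed anticanonical divisor is well known; see~\cite{AS,an} for Schubert and Bott--Samelson varieties.

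We take for $S$ the quotient by $R$ of a large open subset of $U^-\backslash G$. Both hypotheses on $h$ follow from the existence of a {\it multilinear\/} vector in the simple module with highest weight $2\rho$. This means that the vector survives the application of all positive root vectors, in decreasing order, and is linear with respect to each of them in turn. This part of the argument is valid for any $G$. For the classical groups, a multilinear vector is a product of minors, one for each antidiagonal of the matrix. Similar products are used for Frobenius splittings of $SL_n/B$ in~\cite{LT}, and their leading monomials occur in the bases of Feigin, Fourier and Littelmann for $\GR{A}{l}$ and $\GR{C}{l}$, see~\cite{FFL1,FFL2}.

We have not found multilinear vectors for $\GR{F}{4}$, $\GR{E}{6}$, $\GR{E}{7}$, $\GR{E}{8}$. In these types our results are only partial (Remark~\ref{rem:exc}).

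\subsection{}
Theorem~\ref{thm:main} has the following consequences.

\textbullet\ \ For any ad-nilpotent ideal $\rr$ of a classical Lie algebra $\g$, the centralisers of $\rr$ in $\cS(\g)$ and in the enveloping algebra $\cU(\g)$ are finitely generated.

\textbullet\ \ Let $\tilde\n$ be the optimisation of a nilradical $\n$ and $\n\subset\rr\subset\tilde\n$. Then the Poisson centre $\cZ(\rr)$ is finitely generated and has rational singularities. Here $\g$ may be exceptional, as long as $L$ has no factor of type $\mathsf E$.

The multilinear vector also shows that Feigin's degeneration of $\BC[G/U]$ is finitely generated for all classical groups.

\subsection{Structure of the article}
Section~\ref{sect:prelim} contains preliminaries on ideals, invariants and the variety $U^-\backslash G$. The criterion for finite generation is proved in Section~\ref{sect:crit} and applied to $R$-invariants in Section~\ref{sect:multi}. In Section~\ref{sect:classical}, we construct multilinear vectors and prove Theorem~\ref{thm:main}. Applications are given in Section~\ref{sect:appl}.

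\underline{Main notation}. Varieties are irreducible and defined over $\BC$.
\begin{itemize}
\item[--] $\g,\be,\ut$ are the Lie algebras of $G,B,U$, and $B^-=TU^-$ is opposite to $B$;
\item[--] $\Delta^+\supset\Pi=\{\alpha_1,\dots,\alpha_l\}$ are the positive and simple roots, and $d=\#\Delta^+$;
\item[--] $\varpi_1,\dots,\varpi_l$ are the fundamental weights, and $\rho$ is their sum;
\item[--] $e_\gamma$ is a nonzero root vector, and $\Delta(\rr)$ is the set of roots of $\rr$;
\item[--] $X_q=\{x\in X\mid q(x)\ne0\}$ for $q\in\BC[X]$;
\item[--] $[a,b]=\{a,a+1,\dots,b\}$, which is empty if $b<a$.
\end{itemize}

\section{Generalities on ad-nilpotent ideals and invariants}\label{sect:prelim}

\subsection{Chains of ideals}\label{subs:chains}
The ad-nilpotent ideals correspond to the upper ideals of $\Delta^+$ with respect to the root order $\prec$. A numbering $\Delta^+=\{\gamma_1,\dots,\gamma_d\}$ is {\it admissible\/} if $\gamma_i\prec\gamma_j$ implies $i<j$. Given such a numbering, set
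\[
 e_k=e_{\gamma_k},\qquad \rr_k=\langle e_{k+1},\dots,e_d\rangle,\qquad R_k=\exp(\rr_k).
\]
Then $\ut=\rr_0\supset\rr_1\supset\dots\supset\rr_d=0$ are ad-nilpotent ideals and $[\ut,\rr_{k-1}]\subset\rr_k$. Hence, for any $U$-module $M$,
\begin{equation}\label{eq:central}
\text{$M^{R_k}$ is $U$-stable, and $e_k$ commutes with $\ut$ on $M^{R_k}$, with kernel $M^{R_{k-1}}$.}
\end{equation}
The numbering is {\it adapted\/} to $\rr$ if $\rr=\rr_m$ for some $m$.

\subsection{Two reductions}
We say that a subgroup $H$ of a reductive group $G$ has {\it property\/} (FR) if assertions {\sf (i)} and {\sf (ii)} of Theorem~\ref{thm:main} hold for all $X$. Three classical results will be used.

\begin{enumerate}
\item[(A)] A rational $G$-algebra $\cA$ is finitely generated if and only if $\cA^U$ is. In that case, $\Spec\cA$ has rational singularities if and only if $\Spec\cA^U$ has. See~\cite[\S\,3 and Theorem\,6]{po86}; the second assertion goes back to Kraft and Luna.
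\item[(B)] The quotient of an affine variety with rational singularities by a reductive group has rational singularities~\cite{bou}.
\item[(C)] $\BC[X]^H\simeq(\BC[X]\otimes\BC[G]^H)^G$, see~\cite[\S\,9]{gr97}.
\end{enumerate}

\begin{lm}\label{lm:red}
Let $\rr$ be an ad-nilpotent ideal and $R=\exp(\rr)$.
\begin{itemize}
\item[\sf (i)] If\/ $\BC[U^-\backslash G]^R$ is finitely generated and its spectrum has rational singularities, then $R$ has property {\rm (FR)}.
\item[\sf (ii)] Let $P=L{\cdot}N\supset B$ be a parabolic subgroup with $T\subset L$ and $N\subset R$. If $R\cap L$ has property {\rm (FR)} in $L$, then $R$ has it in $G$.
\end{itemize}
\end{lm}
\begin{proof}
{\sf (i)} By (A), applied to left translations, $\BC[G]^R$ is finitely generated and $G\md R$ has rational singularities. A product of varieties with rational singularities has rational singularities. It remains to use (C), Hilbert's theorem and (B).

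{\sf (ii)} We have $(\BC[X]^N)^{U\cap L}=\BC[X]^U$. Applying (A) first to $G$ and then to $L$, we see that $N$ has property (FR). Now $X\md N$ is an affine $L$-variety and $\BC[X]^R=\BC[X\md N]^{R\cap L}$.
\end{proof}

\subsection{The variety $U^-\backslash G$}\label{subs:Y}
From here to the end of Section~\ref{sect:multi}, $G$ is simple and simply connected. The variety $Y=U^-\backslash G$ is smooth and quasi-affine, and $G$ acts on $\cB=\BC[Y]$ by right translations. One has $\cB=\bigoplus_\lambda\cB_\lambda$, where
\[
 \cB_\lambda=\{F\in\cB\mid F(tg)=\lambda(t)F(g)\ \text{ for } t\in T,\ g\in G\}
\]
is the simple module with highest weight $\lambda$. If $\lambda$ is regular dominant, then $\cB_\lambda$ is the space of sections of an ample line bundle on $B^-\backslash G$. Since $Y\to B^-\backslash G$ is an affine morphism,
\begin{equation}\label{eq:affine}
\text{$Y_q$ is affine whenever $\lambda$ is regular dominant and $0\ne q\in\cB_\lambda$.}
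\end{equation}

Let $p_i\in\cB_{\varpi_i}$ be the highest weight vector with $p_i(1)=1$, and $p=p_1\cdots p_l$. The open $B$-orbit in $Y$ is $Y_p\simeq T\times U$. Fix an admissible numbering and write $u=\exp(x_1e_1)\cdots\exp(x_de_d)$ for $u\in U$. Then $\BC[Y_p]=\BC[p_1^{\pm1},\dots,p_l^{\pm1},x_1,\dots,x_d]$. The field of $R_k$-invariants is
\[
 K_k:=\BC(Y)^{R_k}=\BC(p_1,\dots,p_l,x_1,\dots,x_k),
\]
and $e_k$ acts on $K_k$ as $\partial/\partial x_k$. For $0\le j\le d$, set
\begin{equation}\label{eq:omega}
 \omega_j=p^2\,\frac{dp_1}{p_1}\wedge\dots\wedge\frac{dp_l}{p_l}\wedge dx_1\wedge\dots\wedge dx_j .
\end{equation}

\begin{lm}\label{lm:forms}
\leavevmode
\begin{itemize}
\item[\sf (i)] The form $\omega_d$ is regular and nowhere vanishing on $Y$.
\item[\sf (ii)] For $1\le k\le j$, let $y_k\in K_k$ satisfy $e_ky_k=1$. Then $\omega_j$ does not change if $x_k$ is replaced with $y_k$ in~\eqref{eq:omega}, for any set of indices $k$.
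\end{itemize}
\end{lm}
\begin{proof}
{\sf (i)} As $U^-$ is unipotent, $Y$ carries a $G$-invariant volume form. The form $\omega_d$ is $U$-invariant. It is also $T$-invariant, because $p^2$ has weight $2\rho$ and $dx_1\wedge\dots\wedge dx_d$ has weight $-2\rho$. Two $B$-invariant volume forms on the orbit $Y_p$ are proportional.

{\sf (ii)} We have $y_k-x_k\in K_{k-1}$. Hence $dy_k-dx_k$ is a combination of the $dp_i$ and $dx_1,\dots,dx_{k-1}$. Make the replacements in decreasing order of $k$.
\end{proof}

\section{A criterion for finite generation}\label{sect:crit}

\noindent
We need the following special case of~\cite[Theorem\,1.2(3)]{BCHM}.

\begin{enumerate}
\item[(D)] Let $\pi:\tilde Z\to Z$ be a projective birational morphism, with $\tilde Z$ smooth and $Z$ affine. Let $E$ be a reduced simple normal crossing divisor on $\tilde Z$ and $D=K_{\tilde Z}+\frac12E$. Then the $\BC[Z]$-algebra $\bigoplus_{k\ge0}H^0(\tilde Z,\mathcal O(\lfloor kD\rfloor))$ is finitely generated.
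\end{enumerate}

\noindent
Indeed, the pair $(\tilde Z,\frac12E)$ is Kawamata log terminal, and any divisor is $\pi$-big because $\pi$ is birational.

\begin{thm}\label{thm:crit}
Let $S$ be a smooth quasi-affine variety of dimension $n$, and $\omega$ a regular nowhere vanishing $n$-form on $S$. Suppose that there is a nonzero $h\in\BC[S]$ such that
\begin{itemize}
\item[\sf (a)] $S_h$ is affine;
\item[\sf (b)] $\displaystyle\omega=h\,\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_n}{z_n}$ \ for some nonzero $z_1,\dots,z_n\in\BC(S)$.
\end{itemize}
Then $\BC[S]$ is finitely generated and $\Spec\BC[S]$ has rational singularities.
\end{thm}
\begin{proof}
{\bf 1}$^o$. If a finitely generated subalgebra $A\subset\BC[S]$ is large enough, then $S$ is an open subset of $Z=\Spec A$. By {\sf (a)}, the algebra $\BC[S]_h=\BC[S_h]$ is finitely generated. So we may also assume that $h\in A$ and $A_h=\BC[S_h]$. Then $Z_h=S_h$, and hence $h$ vanishes on $Z\setminus S$.

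Choose a projective resolution $\pi:\tilde Z\to Z$ that is an isomorphism over $S$ and such that $E=\tilde Z\setminus S$ is a simple normal crossing divisor. Let $E_j$ be a component of $E$, with local equation $t$. Write $z_i=t^{a_i}u_i$, where $u_i$ is a unit at the generic point of $E_j$. Then $dz_i/z_i=a_i\,dt/t+du_i/u_i$, so that $\ord_{E_j}(\omega/h)\ge-1$ by {\sf (b)}. On the other hand, $\ord_{E_j}h\ge1$. Therefore
\begin{equation}\label{eq:regular}
 \text{$\omega$ is regular on $\tilde Z$.}
\end{equation}

{\bf 2}$^o$. Take $K_{\tilde Z}=\operatorname{div}\omega$. This divisor is effective by~\eqref{eq:regular}, and it is supported on $E$. Thus $D=K_{\tilde Z}+\frac12E$ is effective and its support is exactly $E$. Consequently, inside $\BC(S)$,
\[
 \BC[S]=\bigcup_{k\ge0}H^0\bigl(\tilde Z,\mathcal O(\lfloor kD\rfloor)\bigr).
\]
Hence $\BC[S]$ is a homomorphic image of the algebra in (D), and it is finitely generated.

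{\bf 3}$^o$. We may now repeat step {\bf 1}$^o$ with $A=\BC[S]$. Then $Z$ is normal, and $Z\setminus S$ has codimension at least two because $\BC[Z]=\BC[S]$. So $\omega$ generates the canonical sheaf of $Z$, and~\eqref{eq:regular} says that $Z$ has canonical singularities. These are rational~\cite{elk}.
\end{proof}

\section{Multilinear vectors and the algebra of $R$-invariants}\label{sect:multi}

\noindent
We keep the notation of Section~\ref{subs:Y}, including the admissible numbering of $\Delta^+$. For $f\in\cB$, set
\[
 f_d=f,\qquad f_{k-1}=e_kf_k\quad(k=d,\dots,1).
\]

\begin{df}
A vector $f\in\cB_{2\rho}$ is {\it multilinear\/} if $e_kf_{k-1}=0$ for all $k\ge1$ and $f_0\ne0$.
\end{df}

\noindent
For such $f$, descending induction and~\eqref{eq:central} show that $f_k\in\cB^{R_k}$. In particular, $f_0$ is a highest weight vector, and we normalise $f$ so that $f_0=p^2$.

\begin{thm}\label{thm:multi}
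Let $\rr$ be an ad-nilpotent ideal with $\Delta(\rr)\cap\Pi=\varnothing$. Suppose that a multilinear vector exists for some admissible numbering adapted to $\rr$. Then $\cB^R$ is finitely generated and $\Spec\cB^R$ has rational singularities.
\end{thm}

Let $\rr=\rr_m$, $\cA=\cB^R$, and $h=f_m\in\cA$. We first construct enough open subsets of $Y$ on which the quotient by $R$ is trivial. A nonzero $q\in\cA$ is said to be {\it trivialising\/} if $Y_q$ is affine and there are functions
\begin{equation}\label{eq:slices}
 y_k\in\BC[Y_q]^{R_k}\quad\text{with}\quad e_ky_k=1\qquad(m<k\le d).
\end{equation}

\begin{lm}\label{lm:chart}
If $q$ is trivialising, then $S(q):=\Spec\cA_q$ is a smooth affine variety with function field $K_m$. The form $\omega_m$ is regular and nowhere vanishing on $S(q)$.
\end{lm}
\begin{proof}
For $k>m$, the derivation $e_k$ of $\BC[Y_q]^{R_k}$ is locally nilpotent and takes $y_k$ to $1$. Therefore $\BC[Y_q]^{R_k}$ is the polynomial ring in $y_k$ over the kernel $\BC[Y_q]^{R_{k-1}}$. Since $\BC[Y_q]^R=\cA_q$, we obtain
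\[
 \BC[Y_q]=\cA_q[y_{m+1},\dots,y_d],\qquad\text{i.e.,}\qquad Y_q\simeq S(q)\times\mathbb A^{d-m}.
\]
This gives the first assertion. By Lemma~\ref{lm:forms}, the form $\omega_m\wedge dy_{m+1}\wedge\dots\wedge dy_d=\omega_d$ is regular and nowhere vanishing on $Y_q$. This gives the second one.
\end{proof}

Let $\dot s_i\in G$ represent the reflection in $\alpha_i$, and set $q_i=\dot s_i{\cdot}p\in\cB_\rho$.

\begin{lm}\label{lm:triv}
The functions $p,q_1,\dots,q_l$ and $h$ are trivialising. The complement of $Y_p\cup Y_{q_1}\cup\dots\cup Y_{q_l}$ in $Y$ has codimension at least two.
\end{lm}
\begin{proof}
All the subsets in question are affine by~\eqref{eq:affine}.

(1) For $p$, take $y_k=x_k$.

(2) The function $q_i$ is invariant under $U'=\dot s_iU\dot s_i^{-1}$, and $Y_{q_i}=Y_p\dot s_i^{-1}\simeq T\times U'$, with $U'$ acting by right translations on the second factor. As $\alpha_i\notin\Delta(\rr)$, we have $R\subset U'$. In particular, $q_i\in\cA$. Write $U'$ as the product of its root subgroups, putting those of $R$ last. The projection to the last factors is an $R$-equivariant morphism $Y_{q_i}\to R$. The pull-backs of $x_{m+1},\dots,x_d$ satisfy~\eqref{eq:slices}.

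(3) For $k>m$, set $g_k=e_{m+1}e_{m+2}\cdots e_{k-1}f_k$; in particular, $g_{m+1}=f_{m+1}$. By~\eqref{eq:central}, $g_k$ is $R_k$-invariant and
\[
 e_kg_k=e_{m+1}\cdots e_{k-1}(e_kf_k)=e_{m+1}\cdots e_{k-1}f_{k-1}=h.
\]
Since $h$ is $R$-invariant, the functions $y_k=g_k/h$ satisfy~\eqref{eq:slices} on $Y_h$.

(4) By the Bruhat decomposition, $Y\setminus Y_p$ is the union of $l$ irreducible divisors, the closures of the sets $U^-\backslash B^-\dot s_iB$. The $i$-th divisor meets $Y_{q_i}$, for instance in the point $U^-\dot s_i^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Let $S\subset\Spec\cA$ be the union of the open subschemes $S(q)$, where $q\in\{p,q_1,\dots,q_l,h\}$. By Lemmas~\ref{lm:chart} and~\ref{lm:triv}, $S$ is a smooth quasi-affine variety, and $\omega_m$ is a nowhere vanishing volume form on it. The subsets $Y_q$ cover $Y$ outside codimension two, so that
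\[
 \BC[S]=\bigcap_q\cA_q=\Bigl(\bigcap_q\BC[Y_q]\Bigr)^R=\cA .
\]
The subset $S_h=S(h)$ is affine, which is condition {\sf (a)} of Theorem~\ref{thm:crit}.

To verify {\sf (b)}, set $z_k=f_k/f_{k-1}\in K_k$ for $1\le k\le m$. Since $e_kf_k=f_{k-1}$ and $e_kf_{k-1}=0$, we have $e_kz_k=1$. Furthermore, $z_1\cdots z_m=h/p^2$. By Lemma~\ref{lm:forms}{\sf (ii)},
\begin{equation}\label{eq:log}
 \omega_m=p^2\bigwedge_{i=1}^l\frac{dp_i}{p_i}\wedge\bigwedge_{k=1}^m dz_k
 =h\bigwedge_{i=1}^l\frac{dp_i}{p_i}\wedge\bigwedge_{k=1}^m\frac{dz_k}{z_k}.
\end{equation}
Thus Theorem~\ref{thm:crit} applies.
\end{proof}

\section{Multilinear vectors for the classical Lie algebras and $\GR{G}{2}$}\label{sect:classical}

\subsection{The matrix order}
Let $\g$ be $\mathfrak{sl}_n$, $\mathfrak{so}_n$ or $\mathfrak{sp}_n$, and $V=\BC^n$ the tautological module, with basis $v_1,\dots,v_n$. Set $\bar\imath=n+1-i$. In the last two cases, we choose the invariant form so that $v_i$ is paired with $v_{\bar\imath}$. Then $\ut$ consists of the strictly upper triangular matrices in $\g$. We identify $\Delta^+$ with the set $\cP$ of pairs $(i,j)$, $1\le i<j\le n$, satisfying the condition in the table below. The last two columns of the table are explained in Section~\ref{subs:minors}.

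\begin{center}
\begin{tabular}{c|c|c|c|c}
type & $n$ & condition & values of $\sigma=i+j$ & total weight\\ \hline
$\GR{A}{l}$ & $l+1$ & none & $3,\dots,2l+1$ & $2\rho-\varpi_l$\\
$\GR{B}{l}$ & $2l+1$ & $i+j\le n$ & $3,\dots,2l+1$ & $2\rho$\\
$\GR{C}{l}$ & $2l$ & $i+j\le n+1$ & $3,\dots,2l+1$ & $2\rho-\varpi_l$\\
$\GR{D}{l}$ & $2l$ & $i+j\le n$ & $3,\dots,2l$ & $2\rho$
\end{tabular}
\end{center}

\noindent
In terms of matrix units, the root vector for $(i,j)\in\cP$ is
\[
 e_{ij}=\begin{cases}E_{ij}&\text{in type $\mathsf A$, and in type $\mathsf C$ if $i+j=n+1$,}\\
 E_{ij}\pm E_{\bar\jmath\,\bar\imath}&\text{otherwise.}\end{cases}
\]
The {\it matrix order\/} on $\cP$ is defined by letting $(a,b)\trianglelefteq(i,j)$ if $a\ge i$ and $b\le j$.

\begin{lm}\label{lm:order}
Let $\rr$ be an ad-nilpotent ideal. After applying a diagram automorphism in type $\mathsf D$ if necessary, there is a linear extension of $(\cP,\trianglelefteq)$ that is an admissible numbering adapted to $\rr$.
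\end{lm}
\begin{proof}
The matrix order is generated by the steps $(i,j)\to(i-1,j)$ and $(i,j)\to(i,j+1)$ inside $\cP$. In types $\mathsf A$, $\mathsf B$, $\mathsf C$, these steps are exactly the additions of a simple root. Thus $\trianglelefteq$ is the root order, and there is nothing to prove.

In type $\GR{D}{l}$, the additions of a simple root are all the above steps except $(i,l)\to(i,l+1)$, together with $(i,l-1)\to(i,l+1)$ and $(i,l)\to(i,l+2)$. Hence $\trianglelefteq$ refines the root order, and its linear extensions are admissible. The sets
\[
 \{i\mid(i,l)\in\Delta(\rr)\}\quad\text{and}\quad\{i\mid(i,l+1)\in\Delta(\rr)\}
\]
are initial segments, and the automorphism permuting $\alpha_{l-1}$ and $\alpha_l$ interchanges them. So we may assume that the first set is contained in the second. Then $\Delta(\rr)$ is an upper ideal for $\trianglelefteq$, and its elements can be numbered last.
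\end{proof}

\subsection{Minors attached to the antidiagonals}\label{subs:minors}
For $J\subset[1,n]$ with $\#J=k$, let $[J]$ be the function on $G$ given by the minor with rows $[1,k]$ and columns $J$. If $k\le l$, then $[J]\in\cB_{\lambda_k}$, where $\lambda_k$ is the weight of $v_1\wedge\dots\wedge v_k$. The linear map $\bigwedge^kV\to\cB$ taking $\bigwedge_{j\in J}v_j$ to $[J]$ is $G$-equivariant. One has $\lambda_k=\varpi_k$, except that $\lambda_l=2\varpi_l$ for $\GR{B}{l}$ and $\lambda_{l-1}=\varpi_{l-1}+\varpi_l$ for $\GR{D}{l}$. (In type $\GR{D}{l}$, we only use $k\le l-1$.)

For each value of $\sigma$ in the table, set $k=k(\sigma)=\lfloor(\sigma-1)/2\rfloor$ and $i_\sigma=\max(1,\sigma-n)$. The {\it antidiagonal\/}
\[
 \cP_\sigma=\{(i,j)\in\cP\mid i+j=\sigma\}=\{(i,\sigma-i)\mid i_\sigma\le i\le k\}
\]
is a chain for $\trianglelefteq$, with largest element $(i_\sigma,\sigma-i_\sigma)$. For $i_\sigma\le i\le k+1$, set
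\[
 J(\sigma,i)=[1,i-1]\cup[\sigma-k,\sigma-i],\qquad M_{\sigma,i}=[J(\sigma,i)].
\]
As $\sigma-k>k$, the set $J(\sigma,i)$ has $k$ elements. The minor $M_{\sigma,k+1}$ is the highest weight vector of $\cB_{\lambda_k}$. The last column of the table gives $\sum_\sigma\lambda_{k(\sigma)}$.

\begin{lm}\label{lm:minors}
Let $i_\sigma\le i\le k(\sigma)$ and $(a,b)\in\cP$. Then
\begin{itemize}
\item[\sf (i)] $e_{ab}M_{\sigma,i}=0$ unless $(a,b)\trianglelefteq(i,\sigma-i)$;
\item[\sf (ii)] $e_{i,\sigma-i}M_{\sigma,i}=\pm M_{\sigma,i+1}$.
\end{itemize}
\end{lm}
\begin{proof}
Let $w=\bigwedge_{j\in J(\sigma,i)}v_j$. If $E_{cc'}w\ne0$ with $c<c'$, then $c\notin J(\sigma,i)$ and $c'\in J(\sigma,i)$. Hence
\begin{equation}\label{eq:window}
 c\ge i\quad\text{and}\quad c'\le\sigma-i.
\end{equation}

{\sf (i)} For the summand $E_{ab}$, this is~\eqref{eq:window}. Suppose that $e_{ab}$ has the second summand $E_{\bar b\bar a}$ and that $E_{\bar b\bar a}w\ne0$. Then $\bar b\ge i$ and $\bar a\le\sigma-i$. Since $a+b\le n$, we obtain $b<\bar a\le\sigma-i$ and $a=n+1-\bar a\ge n+1-\sigma+i\ge i$. The last inequality holds because $\sigma\le n+1$ outside type $\mathsf A$.

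{\sf (ii)} The matrix $E_{i,\sigma-i}$ replaces the index $\sigma-i$ with $i$, and so takes $J(\sigma,i)$ to $J(\sigma,i+1)$. If the second summand is present, then $\sigma\le n$. Its column index is then $\bar\imath>\sigma-i$, so that it kills $w$ by~\eqref{eq:window}.
\end{proof}

\begin{prop}\label{prop:classical}
Set $f=\prod_\sigma M_{\sigma,i_\sigma}$ in types $\mathsf B$ and $\mathsf D$, and $f=p_l\prod_\sigma M_{\sigma,i_\sigma}$ in types $\mathsf A$ and $\mathsf C$. Then $f$ is multilinear for every linear extension $\gamma_1,\dots,\gamma_d$ of $(\cP,\trianglelefteq)$.
\end{prop}
\begin{proof}
By the table, $f\in\cB_{2\rho}$. The factor $p_l$ is $U$-invariant, and we omit it below.

For $0\le r\le d$, the set $\Phi_r=\{\gamma_1,\dots,\gamma_r\}$ is a lower ideal for $\trianglelefteq$. Let $i(\sigma,r)$ be the least $i$ such that $(i,\sigma-i)\in\Phi_r$; if there is none, let $i(\sigma,r)=k(\sigma)+1$. Set
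\[
 F_r=\prod_\sigma M_{\sigma,i(\sigma,r)}.
\]
Then $F_d=f$, and $F_0$ is a product of highest weight vectors.

If $j>r$, then $\gamma_j$ does not lie below any element of $\Phi_r$. By Lemma~\ref{lm:minors}{\sf (i)}, $e_j$ kills each factor of $F_r$, whence $e_jF_r=0$.

Next, $\gamma_r$ is a maximal element of $\Phi_r$. If $\gamma_r\in\cP_\tau$, then $\gamma_r=(i,\tau-i)$ with $i=i(\tau,r)$. By Lemma~\ref{lm:minors}, $e_r$ kills the factors of $F_r$ with $\sigma\ne\tau$, and it takes $M_{\tau,i}$ to $\pm M_{\tau,i+1}$. Hence $e_rF_r=\pm F_{r-1}$.

Thus $f_r=\pm F_r$ for all $r$. It follows that $e_rf_{r-1}=0$ and $f_0\ne0$.
\end{proof}

\begin{ex}
For $\mathfrak{so}_7$, we have $f=[2]\,[3]\,[34]\,[45]\,[456]$. Let $\rr$ be spanned by the root spaces of height at least $4$, so that $\Delta(\rr)=\{(1,5),(1,6)\}$. This ideal is not fat. Here
\[
 h=e_{15}e_{16}f=\pm[2]\,[3]\,[34]\,[14]\,[145].
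\]
\end{ex}

\subsection{The case of $\GR{G}{2}$}
Let $\alpha$ be the short simple root and $\beta$ the long one. Let $v_1,\dots,v_7$ be a basis of the $7$-dimensional module, with weights
\[
 2\alpha+\beta,\ \ \alpha+\beta,\ \ \alpha,\ \ 0,\ \ -\alpha,\ \ -\alpha-\beta,\ \ -2\alpha-\beta .
\]
Define the minors $[J]$ as above. The minors of size $1$ and $2$ lie in the two fundamental modules.

\begin{lm}\label{lm:G2}
The vector $f=[2]\,[3]\,[34]\,[57]$ is multilinear for every admissible numbering.
\end{lm}
\begin{proof}
There are two admissible numberings, which differ in the order of $\alpha$ and $\beta$. Apply the root vectors in decreasing order. Each of them changes one factor, up to a nonzero scalar, as follows:
\[
\begin{array}{c|c|c|c|c|c}
3\alpha+2\beta&3\alpha+\beta&2\alpha+\beta&\alpha+\beta&\alpha&\beta\\ \hline
{[57]\to[25]}&{[25]\to[12]}&{[34]\to[13]}&{[3]\to[1]}&{[2]\to[1]}&{[13]\to[12]}
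\end{array}
\]
The list of weights shows that, at each step, the root vector kills the other three factors and also the new one. The final product is $[1]^2[12]^2=p^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $B$ normalise $H$, and let $R$ be the unipotent radical of $H$. Then $RB$ is connected and solvable, so that $R\subset U$ and $R=\exp(\rr)$ for an ad-nilpotent ideal $\rr$. Since $H/R$ is reductive, Hilbert's theorem and (B) show that it is enough to prove property (FR) for $R$.

We argue by induction on the semisimple rank of $G$. We may replace $G$ with the simply connected cover of its derived group. Then $R$ is the product of its intersections with the simple factors, and the invariants can be taken one factor at a time. Hence we may assume that $G$ is simple and simply connected.

\textbullet\ \ Suppose that $\Delta(\rr)$ contains a simple root $\alpha$. Then $R$ contains the unipotent radical of the maximal parabolic subgroup $L{\cdot}N$ corresponding to $\alpha$. The group $L$ has smaller semisimple rank and no factors of type $\mathsf E$ or $\mathsf F$, and $R\cap L$ is normalised by $B\cap L$. The induction hypothesis and Lemma~\ref{lm:red}{\sf (ii)} apply.

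\textbullet\ \ Suppose that $\Delta(\rr)\cap\Pi=\varnothing$. Property (FR) is preserved by automorphisms of $G$. So, by Lemma~\ref{lm:order}, Proposition~\ref{prop:classical} and Lemma~\ref{lm:G2}, we may assume that there is a multilinear vector for a numbering adapted to $\rr$. Theorem~\ref{thm:multi} and Lemma~\ref{lm:red}{\sf (i)} complete the proof. \qed

\begin{rmk}\label{rem:exc}
Let $G$ be of type $\mathsf E$ or $\mathsf F$, and let $L$ be the Levi subgroup with simple roots $\Pi\setminus\Delta(\rr)$. If $L$ has no factors of type $\mathsf E$ or $\mathsf F$, then $R$ has property (FR), by Lemma~\ref{lm:red}{\sf (ii)} and Theorem~\ref{thm:main}. For $\GR{F}{4}$ and $\GR{E}{6}$, this covers every ideal that contains a simple root space. To settle all the remaining cases, it would be sufficient to find, for each ideal, one multilinear vector in $\cB_{2\rho}$.
\end{rmk}

\section{Poisson centres and other applications}\label{sect:appl}

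\subsection{Centralisers of ideals}
The Poisson centraliser of $\rr$ in $\cS(\g)$ is $\cS(\g)^R=\BC[\g^*]^R$. Symmetrisation shows that it is also the associated graded algebra of $\cU(\g)^\rr$. Therefore Theorem~\ref{thm:main} yields the following.

\begin{cl}
Let $\rr$ be an ad-nilpotent ideal of a simple Lie algebra $\g$ that is classical or of type $\GR{G}{2}$. Then $\cS(\g)^R$ is finitely generated and has rational singularities, and\/ $\cU(\g)^\rr$ is finitely generated and Noetherian.
\end{cl}

\subsection{The Poisson centre}
Now let $\g$ be an arbitrary simple Lie algebra. For a Lie algebra $\q$, let $\cZ(\q)=\cS(\q)^\q$ and $\bb(\q)=(\dim\q+\operatorname{ind}\q)/2$. The largest transcendence degree of a Poisson-commutative subalgebra of $\cS(\q)$ equals $\bb(\q)$, see~\cite{vi90,sad}. The {\it optimisation\/} $\tilde\n$ of a nilradical $\n$ is the largest nilradical that contains the same roots of the Kostant cascade as $\n$. One has $\bb(\n)=\bb(\tilde\n)$, see~\cite{jos77} and~\cite[Prop.\,2.3]{p23}.

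\begin{thm}\label{thm:centre}
Let $\n\ne0$ be the nilradical of a parabolic subalgebra containing $\be$, and let $\rr$ be an ad-nilpotent ideal with $\n\subset\rr\subset\tilde\n$. Suppose that the Levi subgroup $L$ has no factor of type $\mathsf E$; this is automatic unless $\g$ is $\GR{E}{7}$ or $\GR{E}{8}$. Then
\[
 \cZ(\rr)=\cZ(\n)^{R\cap L}.
\]
This algebra is finitely generated, and its spectrum is factorial and Gorenstein, with rational singularities.
\end{thm}
\begin{proof}
We first show that $\cZ(\rr)\subset\cS(\n)$, as in~\cite[Prop.\,5.5]{CP}. Take a Poisson-commutative subalgebra $\mathcal C\subset\cS(\n)$ of transcendence degree $\bb(\n)$. Together, $\mathcal C$ and $\cZ(\rr)$ generate a Poisson-commutative subalgebra of $\cS(\tilde\n)$. Since $\bb(\tilde\n)=\bb(\n)$, the algebra $\cZ(\rr)$ is algebraic over $\mathcal C$. But $\cS(\n)$ is algebraically closed in $\cS(\tilde\n)$, whence the inclusion. Thus $\cZ(\rr)=\cS(\n)^R=\cZ(\n)^{R\cap L}$.

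By~\cite[Theorem\,6.7]{p23}, $\Spec\cZ(\n)$ is an affine $L$-variety with rational singularities. The group $R\cap L$ is normalised by $B\cap L$, and the proper Levi subgroup $L$ has no factor of type $\mathsf F$. So Theorem~\ref{thm:main} applies. Finally, $\cZ(\rr)$ is factorial, being the algebra of invariants of a unipotent group in a polynomial ring. A factorial Cohen--Macaulay affine algebra is Gorenstein.
\end{proof}

Since $\rr$ is nilpotent, the centre of $\cU(\rr)$ is isomorphic to $\cZ(\rr)$ and has the same properties. We do not know whether $\cZ(\rr)$ is finitely generated for {\it every\/} ad-nilpotent ideal. The module $\rr^*$ is not a $G$-variety, so Theorem~\ref{thm:main} does not apply to it directly.

\subsection{Feigin's degeneration}
Let $o$ be the base point of $\cF=B^-\backslash G$. Filter each $\cB_\lambda$ by the order of vanishing at $o$. This filtration is dual to the PBW filtration, and $\operatorname{gr}\cB$ is the degeneration introduced in~\cite{fe}. For $\GR{A}{l}$ and $\GR{C}{l}$, its finite generation is known from~\cite{FFL1,FFL2}.

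\begin{prop}
For every classical simple group, the blow-up $\tilde\cF$ of $\cF$ at $o$ has a finitely generated Cox ring, and\/ $\operatorname{gr}\cB$ is finitely generated.
\end{prop}
\begin{proof}
We may assume that $d\ge2$. Let $D\subset\cF$ be the divisor of the vector $f$ from Proposition~\ref{prop:classical}. As in~\eqref{eq:log}, we have
\[
 (p^2/f)\,dx_1\wedge\dots\wedge dx_d=\bigwedge_{k=1}^d dz_k/z_k .
\]
The divisor of this form on $\cF$ is $-D$, and the form has at most simple poles on any smooth model. Hence $D$ is anticanonical and $(\cF,D)$ is log canonical.

In the minor $M_{\sigma,i_\sigma}$, the last $\#\cP_\sigma$ columns vanish at the identity. Therefore $D$ has multiplicity at least $\sum_\sigma\#\cP_\sigma=d$ at $o$.

Take a rational $t$ with $0<t<1/d$. The pair $(\cF,(1-t)D)$ is Kawamata log terminal, and $-(K_\cF+(1-t)D)=-tK_\cF$ is ample. In the crepant pull-back of this pair to $\tilde\cF$, the exceptional divisor $E$ has coefficient at least $(1-t)d-(d-1)>0$. Increasing this coefficient slightly, we obtain a log Fano pair on $\tilde\cF$. By~\cite[Cor.\,1.3.2]{BCHM}, the Cox ring of $\tilde\cF$ is finitely generated. The algebra $\operatorname{gr}\cB$ is its quotient by the canonical section of $E$.
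\end{proof}

\end{document}
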